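\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\begin{document}

\title{Size of the general term and convergence of the Poincar\'e series of Lotka-Volterra saddles.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The size of the general term of the Poincar\'e series is determined for planar Lotka-Volterra systems with eigenvalues $1$ and $-\alpha$. For a typical interaction matrix, the radius of convergence is comparable to $\exp(-B/(1+\alpha))$, where $B$ is the Bruno sum of $\alpha$. The series converges for all matrices if and only if $B$ is finite. In the resonant case, the size of the first saddle quantity is obtained. A perturbed Riccati system is treated as an example.
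\end{abstract}

\section{Poincar\'e series and small divisors.}

Consider a Lotka-Volterra (L.V.) system with complex coefficients:
\begin{equation}
\dot x_i=x_i\Big(\lambda_i+\sum_{j=1}^N M_{ij}x_j\Big),\qquad (i=1,\dots,N). \label{LV}
\end{equation}
Without resonances, a unique formal transformation tangent to the identity reduces it to $\dot y_i=\lambda_iy_i$. We write this Poincar\'e series as
\begin{equation}
x_i=y_ie^{g_i(y)}=y_i\sum_{m\in\mathbb N^N}b_i(m)y^m,\qquad
Dg_i=\sum_jM_{ij}y_je^{g_j}, \label{PS}
\end{equation}
where $D=\sum_j\lambda_jy_j\partial_{y_j}$ and $g_i(0)=0$. Louies and Brenig \cite{LB} found its general term:
\begin{equation}
x_i=y_i\sum_{n\ge0}\ \sum_{i_1,\dots,i_n}\ \prod_{k=1}^n
\frac{M_{ii_k}+M_{i_1i_k}+\dots+M_{i_{k-1}i_k}}{\lambda_{i_k}+\dots+\lambda_{i_n}}\;y_{i_k}. \label{LB}
\end{equation}
In particular, $b_i(m)$ is a homogeneous polynomial of degree $|m|=\sum m_j$ in $M$. Formula (\ref{LB}) does not decide convergence, because its many terms may cancel. Indeed they do cancel for integrable systems.

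We take $N=2$. Small divisors then occur only if $\lambda_2/\lambda_1$ is a negative irrational, so we put $\lambda=(1,-\alpha)$ with $\alpha>0$. Let $p_k/q_k$, $k\ge0$, be the convergents of $\alpha$, and set
\[
B_n=\sum_{p_k+q_k\le n}\frac{\log q_{k+1}}{q_k},\qquad B=\lim_{n\to\infty}B_n .
\]
Bruno proved that $B<\infty$ implies convergence \cite{Bruno}. The best lower bounds on the radius are those of Giorgilli and Marmi \cite{GM} and of Fauvet, Menous and Sauzin \cite{FMS}. The latter use \'Ecalle's tree expansions \cite{Ecalle}, which give the general term for any non-resonant vector field.

In the other direction, Il'yashenko \cite{Il} deduced divergence from that of the homological equation. This requires the terms of $B$ to be unbounded. For every $\alpha$ with $B=\infty$, P\'erez-Marco and Yoccoz \cite{PMY} obtained a non-linearizable analytic saddle, by a construction that does not yield polynomial fields. A family such as (\ref{LV}) is either always or almost never linearizable \cite{Il,PM}, but this does not say which case occurs. For the integrable and linearizable strata of quadratic and L.V. saddles, see \cite{CMR,CR}.

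Much more is known for maps. For the quadratic polynomial, Bruno's condition is necessary \cite{Yoccoz}, and the Siegel disc has size comparable to $e^{-B}$ \cite{Yoccoz,BC}. Necessity has recently been extended to all polynomials \cite{DLZ} and all rational maps \cite{Geyer} of degree at least two. These proofs use the covering properties of the map. Davie's two-sided estimate for the semistandard map \cite{Davie} uses the positivity of all terms of the series. Neither property is available for (\ref{LV}).

Our purpose is to prove the corresponding two-sided estimates for (\ref{LB}). We know of no published estimate of this kind for non-resonant polynomial vector fields. Fix $A\ge1$ and let $\alpha\in[1/A,A]$. Throughout, $c$, $C$ and the constants implied by $O$ and $\asymp$ depend only on $A$. Put $\|M\|=\max|M_{ij}|$ and
\[
G_n=\max\big\{|b_i(m)|^{1/|m|}:\ 1\le|m|\le n,\ i=1,2,\ \|M\|\le1\big\}.
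\]
Let $\rho(M)$ be the radius of the largest bidisc $|y_1|,|y_2|<\rho$ in which (\ref{PS}) converges.

\begin{theorem}
For every irrational $\alpha$ and every $n\ge1$,
\[
\Big|\log G_n-\frac{B_n}{1+\alpha}\Big|\le C .
\]
\end{theorem}

\begin{theorem}
Let $\alpha$ be irrational and $\rho_\alpha=\exp(-B/(1+\alpha))$.

(a) If $B<\infty$, then $\rho(M)\ge c\rho_\alpha$ for $\|M\|\le1$. For each $K>0$, the proportion of real matrices $M\in[-1,1]^4$ with $\rho(M)>K\rho_\alpha$ is at most $C/K$.

(b) If $B=\infty$, then $\rho(M)=0$ for all complex $M$ outside a pluripolar set, and for almost all real $M$.
\end{theorem}

For $\alpha=p/q$ in lowest terms, the normal form starts with $\dot y_i=y_i(\lambda_i+c_iy_1^py_2^q+\dots)$. The first saddle quantity is $\alpha c_1+c_2$.

\begin{theorem}
If $\alpha=p/q$ has convergents $p_0/q_0,\dots,p_L/q_L=p/q$, then
\[
\Big|\frac1q\log\max_{\|M\|\le1}|\alpha c_1+c_2|-\sum_{k<L}\frac{\log q_{k+1}}{q_k}\Big|\le C .
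\]
\end{theorem}

The upper bounds on the coefficients, and hence $\rho\ge c\rho_\alpha$, are essentially known \cite{GM,FMS}. The opposite inequalities are the new part.

To prove them we perturb the projective Riccati system of \cite{LB} by a parameter $\mu$. As in \cite{Il,Yoccoz,PM}, we use the subharmonicity in $\mu$ of the logarithm of a coefficient. As $|\mu|$ grows, the near-resonances $p_k/q_k$ start to act one at a time, the highest first. At each of them we construct a harmonic majorant which is almost attained near $\mu=0$. It must then be almost attained farther away, and this adds one term of $B$ to the lower bound.

\section{Counting the divisors, and a test family.}

Until the proof of Theorem 3, $\alpha$ is irrational. Put $\varepsilon_{-1}=1$, $\varepsilon_k=|p_k-\alpha q_k|$ and $\beta_k=q_k^{-1}\log(1/\varepsilon_k)$. We use the standard relations
\[
\frac1{2q_{k+1}}<\varepsilon_k<\frac1{q_{k+1}},\qquad
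\varepsilon_k+\varepsilon_{k+1}\le\varepsilon_{k-1},\qquad q_{k+2}\ge2q_k .
\]
Thus the partial sums of $\sum\beta_k$ and of $B$ differ by $O(1)$. Divisors of order $n$ will be measured in two ways:
\begin{align*}
\text{(I)}\quad&\langle n\rangle=\dist(n\alpha,\mathbb Z),&&\nu_k=q_k;\\
\text{(II)}\quad&\langle n\rangle=\dist(n,(1+\alpha)\mathbb Z),&&\nu_k=p_k+q_k .
\end{align*}
In both cases $\langle n\pm n'\rangle\le\langle n\rangle+\langle n'\rangle$, and
\begin{equation}
\langle n\rangle\ge\varepsilon_{k-1}\quad\text{for }1\le n<\nu_k . \label{best}
\end{equation}
In case (I), this is the best approximation property. In case (II), suppose that $m_1+m_2=n\ge1$ and $|m_1-\alpha m_2|<\varepsilon_{k-1}$. Then $m_2\ge1$, so $m_2\ge q_k$ by (I), and $m_1>\alpha q_k-\varepsilon_{k-1}\ge p_k-1$. Hence $n\ge p_k+q_k$.

Given $j\ge-1$, let $\omega_n=\min(1,2\langle n\rangle/\varepsilon_j)$ and define
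\[
d_n=\omega_n^{-1}\max\{d_{n_1}\cdots d_{n_r}:\ r\ge0,\ n_i\ge1,\ n_1+\dots+n_r<n\}.
\]
The following is a variant of the counting lemmas of Bruno and Davie \cite{Bruno,Davie}.

\begin{lemma}
If $L\ge j$ and $n<\nu_{L+1}$, then
\[
\log d_n\le n\sum_{k=j+1}^L\frac{\log(1/\varepsilon_k)+3/2}{\nu_k}.
\]
\end{lemma}

\begin{proof}
The number $d_n$ is a product of factors $1/\omega_{n(v)}$ over the vertices $v$ of a rooted tree. The root has label $n$, and each label exceeds the sum of the labels of its children. Mark the vertices with $\langle n(v)\rangle<s$, and let $\mathcal N(s)$ be their number. Then
\[
\log d_n=\int_0^{\varepsilon_j/2}\mathcal N(s)\,\frac{ds}s,
\]
and $\mathcal N(s)=0$ for $s\le\varepsilon_L$.

Let $\varepsilon_k/2<s\le\varepsilon_{k-1}/2$ and $r=\lfloor\varepsilon_{k-1}/s\rfloor\ge2$. The marked vertices form a forest for the induced order. Subtract from the label of each of them the labels of its children in this forest. The remainders are positive integers with sum at most $n$.

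At most $\mathcal N/r$ marked vertices have $r$ or more children. For every other one, the remainder $n'$ satisfies $\langle n'\rangle<rs\le\varepsilon_{k-1}$, so $n'\ge\nu_k$ by (\ref{best}). Therefore
\[
\mathcal N(s)\le\frac r{r-1}\,\frac n{\nu_k}\le\Big(1+\frac{3s}{\varepsilon_{k-1}}\Big)\frac n{\nu_k}.
\]
Integrating and summing over $k$ gives the result.
\end{proof}

The upper bound in Theorem 1 follows. Take case (II), $j=-1$ and $\|M\|\le1$. Let $g_i(m)$ be the coefficients of $g_i$, and let $\Gamma=\sum\Gamma_nz^n$ be the convergent solution of $\Gamma=4ze^\Gamma$. Since $|m\cdot\lambda|\ge\langle|m|\rangle\ge\omega_{|m|}/2$, induction in (\ref{PS}) gives $\sum_{|m|=n}|g_i(m)|\le d_n\Gamma_n$. Also,
\begin{equation}
\frac{q_k}{p_k+q_k}=\frac1{1+\alpha}+O(\varepsilon_k/q_k). \label{ratio}
\end{equation}
Lemma 1 thus yields $\log d_{n'}\le n'(B_n/(1+\alpha)+C)$ for all $n'\le n$. Passing from $g_i$ to $e^{g_i}$, we get $\log G_n\le B_n/(1+\alpha)+C$.

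For the lower bound we use the family
\begin{equation}
\dot x_1=x_1(1+x_1-\alpha x_2+\mu x_2),\qquad
\dot x_2=x_2(-\alpha+x_1-\alpha x_2), \label{family}
\end{equation}
whose matrix we call $M_\mu$. In the variables $(\xi,\eta)=(x_1,x_2)/(1+x_1+x_2)$, with $\ell=1-\xi-\eta$, it becomes
\[
\dot\xi/\xi=1+\mu\eta(1-\xi)/\ell,\qquad \dot\eta/\eta=-\alpha-\mu\xi\eta/\ell .
\]
Its orbits therefore satisfy
\begin{equation}
\frac{d\log\eta}{d\log\xi}=-\alpha+f(\xi,\eta),\qquad
f=\frac{\mu\eta\,(\alpha-(1+\alpha)\xi)}{\ell+\mu\eta(1-\xi)}. \label{orbit}
\end{equation}
We write $D=\xi\partial_\xi-\alpha w\partial_w$ in the variables $(\xi,w)$, and similarly in any other pair. Equation (\ref{orbit}) is linearized by a unique formal substitution $\eta=w\Phi(\xi,w)$, where
\begin{equation}
\Phi=1+\sum_{m_2\ge1}\Phi_m(\mu)\,\xi^{m_1}w^{m_2},\qquad D\log\Phi=f(\xi,w\Phi). \label{Phi}
\end{equation}
Since $f$ is a power series in $\xi$, $\eta$ and $\mu\eta$, each $\Phi_m$ is a polynomial in $\mu$ of degree at most $m_2$. Expanding $1/\ell$ gives, for $m_1,m_2\ge1$,
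\begin{equation}
\Phi_m'(0)=-\frac{\alpha+m\cdot\lambda}{m\cdot\lambda}\;\frac1{m_1}\binom{|m|-2}{m_1-1}. \label{first}
\end{equation}

We now relate $\Phi$ to the Poincar\'e series. Put $\tilde g_i=g_i-\log(1+x_1+x_2)$, so that $\xi=y_1e^{\tilde g_1}$ and $\eta=y_2e^{\tilde g_2}$. Set $w=y_2e^{-\alpha\tilde g_1}$. The map $y\mapsto(\xi,w)$ sends $D$ to $(1+D\tilde g_1)D$. Hence $\eta/w=e^{\tilde g_2+\alpha\tilde g_1}$ solves (\ref{Phi}) and equals $\Phi$. Moreover,
\[
d\log\xi\wedge d\log w=(1+D\tilde g_1)\,d\log y_1\wedge d\log y_2 .
\]
Changing variables in Cauchy's integral, as in Lagrange inversion, we obtain
\begin{equation}
\Phi_m=[y^m]\ (1+D\tilde g_1)\exp\big(\tilde g_2+(\alpha-m\cdot\lambda)\tilde g_1\big), \label{Lag}
\end{equation}
where $[y^m]$ extracts a coefficient. The change of variables involves only finite jets, so (\ref{Lag}) also holds for divergent series.

\section{Structure of the series near one resonance.}

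Fix a convergent $p/q$ with $\varepsilon=|p-\alpha q|\le1/(2A)$. Then $\sigma=p/q$ lies in $[1/(2A),2A]$. Put $a_1=p/(p+q)$ and $a_2=q/(p+q)$. In this section $\xi$ stays on the circle $|\xi|=a_1$. Define
\[
Z=\Big(\frac\xi{a_1}\Big)^p\Big(\frac\eta{a_2}\Big)^q,\qquad
h=\frac{\eta(\sigma-(1+\sigma)\xi)}\ell,\qquad
\gamma=\frac1q\binom{p+q-2}{p-1}a_1^pa_2^q .
\]
Stirling's formula gives $\gamma\asymp q^{-3/2}$. Let $\bar h(Z)$ be the mean of $h$ on the closed curve $(\xi e^{is},\eta e^{-i\sigma s})$, $0\le s\le2\pi q$, along which $Z$ is constant. We need $\bar h$ beyond its disc of convergence, in a dented disc of the kind used in singularity analysis \cite{FO}:
\[
\Delta=\{Z:\ |Z|<1+r_0,\ Z\ne1,\ |\arg(Z-1)|>\pi/4\}.
\]

\begin{lemma}
There is $r_0\in(0,1/2]$, depending only on $A$, such that $|\ell|\ge c|1-Z|/q$ for $Z\in\Delta$. The function $F=-\bar h/\gamma=Z+O(Z^2)$ has nonnegative Taylor coefficients, is holomorphic on $\Delta$, and satisfies $|F'(Z)|\le C|1-Z|^{-1/2}$ there.
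\end{lemma}

\begin{proof}
Let $\psi=(a_1/\xi)^p(a_2/(1-\xi))^q$, with $\xi=a_1e^{i\theta}$ and $|\theta|\le\pi$. Then
\begin{gather*}
|\psi|=\big(1+2\sigma(1+\sigma)(1-\cos\theta)\big)^{-q/2}\le e^{-cq\theta^2},\\
\log(1/\psi)=\tfrac12\sigma(1+\sigma)q\theta^2+O(q|\theta|^3).
\end{gather*}
We claim that, for $Z\in\Delta$,
\begin{equation}
|1-Z\psi|\ge c\big(|1-Z|+\min(q\theta^2,1)\big). \label{dent}
\end{equation}
This is clear if $|\psi|\le1/(1+2r_0)$. Otherwise $q\theta^2\le Cr_0$. For small $r_0$, the number $1/\psi-1$ then has modulus $\asymp q\theta^2$ and argument in $[-\pi/8,\pi/8]$. It makes an angle of at least $\pi/8$ with $Z-1$, which proves (\ref{dent}).

Put $z=\eta/(1-\xi)$. Then $z^q=Z\psi$, $\ell=(1-\xi)(1-z)$ and $|1-z^q|\le2q|1-z|$. This gives the bound on $\ell$.

Above each $\xi$, the closed curve passes through the $q$ rotations of $z$ by $q$-th roots of unity. The mean of $z/(1-z)$ over them is $z^q/(1-z^q)$. Since $(\sigma-(1+\sigma)\xi)\,d\xi/\xi=-(1-\xi)\,d\psi/(q\psi)$, we find
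\[
\bar h(Z)=\frac{-1}{2\pi iq}\oint\frac{(1-\xi)Z\,d\psi}{1-Z\psi},\qquad
\bar h'(Z)=\frac{-1}{2\pi iq}\oint\frac{\psi\,d\xi}{1-Z\psi},
\]
the second formula by parts. The residue of $\psi^k$ at $0$ is positive for each $k\ge1$, and equals $q\gamma$ for $k=1$. Finally, (\ref{dent}) and the bound on $|\psi|$ give $|\bar h'|\le Cq^{-3/2}|1-Z|^{-1/2}$.
\end{proof}

Integrating along segments from $1$, we see that $|F|\le C$ and $|F(Z)-F(1)|\le C|Z-1|^{1/2}$ on $\Delta$, with $1\le F(1)\le C$.

Averaging (\ref{orbit}) will lead to the field $V(Z)=Z(1+\tau F(Z))$, with $\tau$ proportional to $\mu$. Its linearization $H_\tau(W)=W+O(W^2)$ solves $WH'=V(H)$. Define
\[
U(\tau)=\int_0^1\frac{\tau F(Z)}{1+\tau F(Z)}\,\frac{dZ}Z,\qquad
\mathcal D=\bigcup_{0\le s\le T}\{\tau:|\tau-s|<\kappa(1+s)\},
\]
where $T\ge3$ and $\kappa=c_0/\log T$.

\begin{lemma}
For a small enough $c_0>0$, depending only on $A$, the function $U$ is holomorphic on $\mathcal D$, and
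\begin{equation}
|U(\tau)-\log(1+\tau)|\le C\,\frac{\log(1+|\tau|)}{1+|\tau|}. \label{U}
\end{equation}
The map $H_\tau$ is univalent from $|W|<R$ into $\Delta$ in both of the following cases:

(i) $\tau\in\mathbb C$ and $R=e^{-U(|\tau|)}$;

(ii) $\tau\in\mathcal D$ and $R=e^{-\re U(\tau)}$.
\end{lemma}

\begin{proof}
Let $\mathcal D_0\supset\mathcal D$ be the union of the discs $|\tau-s|<(1+s)/(2F(1))$, $s\ge0$. There, $\re(1+\tau\phi)\ge(1+|\tau|\phi)/3$ for $0\le\phi\le F(1)$. On $[0,1]$ we have $0\le F(Z)-Z\le CZ^2$. Replacing $F$ by $Z$ turns $U$ into $\log(1+\tau)$, with an error at most
\[
C\int_0^1\frac{|\tau|Z\,dZ}{(1+|\tau|Z)^2}.
\]
This proves (\ref{U}) on all of $\mathcal D_0$.

For $\tau\in\mathcal D$ we have $\big|\tau-|\tau|\big|\le4\kappa(1+|\tau|)$. Apply Cauchy's estimate to $U-\log(1+\tau)$ in $\mathcal D_0$, and use $(1+|\tau|)^2-|1+\tau|^2=2(|\tau|-\re\tau)$. The result is
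\begin{equation}
U(|\tau|)-\re U(\tau)\le Cc_0/(1+|\tau|). \label{gap}
\end{equation}

For $\tau\in\mathcal D_0$, the inverse of $H_\tau$ continues along $[0,1)$ as
\[
Y(Z)=Z\exp\Big(-\int_0^Z\frac{\tau F(s)}{1+\tau F(s)}\frac{ds}s\Big).
\]
Since $Y'/Y=1/V$ has positive real part, $|Y|$ increases from $0$ to $e^{-\re U(\tau)}$.

The coefficients of $H_\tau$ are polynomials in $\tau$ with nonnegative coefficients. By Pringsheim's theorem, $H_{|\tau|}$ converges for $|W|<e^{-U(|\tau|)}$. In that disc, $|H_\tau(W)|\le H_{|\tau|}(|W|)<1$.

Univalence holds on any centred disc mapped into $\Delta$. Indeed, $H(W_1)=H(W_2)$ implies $H(W_1e^{-s})=H(W_2e^{-s})$ for $s\ge0$, by uniqueness for the differential equation. Letting $s\to\infty$ gives $W_1=W_2$. This proves (i).

For (ii), let $R'$ be the radius of the largest centred disc that $H=H_\tau$ maps holomorphically into $\Delta$. Suppose that $R'<e^{-\re U(\tau)}$, and define $Z'\in(0,1)$ by $|Y(Z')|=R'$. From (i), (\ref{gap}) and $|WH'|\le C(1+|\tau|)$, we get $|H|\le1+\vartheta$ on $|W|<R'$, with $\vartheta=Cc_0$. Also,
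\[
|V(Z)-(1+|\tau|F(1))|\le C(|Z-1|^{1/2}+\kappa)(1+|\tau|).
\]
Choose $c_0$ so that $5\vartheta<r_0$, and so that $\re V>0$ and $|\arg V|\le\pi/8$ at the points of $\Delta$ with $|Z-1|\le5\vartheta$.

For $0<r<R'$, the curve $\theta\mapsto H(re^{i\theta})$ has velocity $iV$ and winds once around $0$. It can meet the positive real axis only in $(0,1)$, and it crosses there upwards. So it meets this axis exactly once, at the point $Z_r<Z'$ where $|Y(Z_r)|=r$.

Let $Z$ be a point of this curve with $|Z-1|\le2\vartheta$. Near $1$ the velocity is within $\pi/8$ of the vertical. Following the curve forwards or backwards from $Z$, we therefore reach the real axis within $|Z-1|\le5\vartheta$, necessarily at $Z_r$. Hence
\[
\re Z-|\im Z|\le Z'<1 .
\]
But the points of $\partial\Delta$ with $|Z|\le1+\vartheta$ satisfy $|Z-1|<2\vartheta$ and $\re Z-|\im Z|=1$. The image of $|W|<R'$ is thus relatively compact in $\Delta$. The local flow of $V$ then extends $H$ to a larger disc, with values in $\Delta$. This contradicts the choice of $R'$.
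\end{proof}

We return to the full equation. Fix $L$, let $m=(p_L,q_L)$, and consider the subharmonic function
\[
v(\mu)=\frac1{q_L}\log\Big(|\Phi_m(\mu)|\,\frac{\alpha^{p_L}}{(1+\alpha)^{p_L+q_L}}\Big).
\]
Call an index $j\ge0$ \emph{strong} if $\log(1/\varepsilon_j)\ge\Lambda_*\sqrt{q_j}$. The large constant $\Lambda_*$ depends only on $A$ and is chosen last. For a strong index $j<L$, we use the above notation with $p/q=p_j/q_j$, and put
\[
\Lambda=\log\frac1\varepsilon,\quad T=\Lambda^4,\quad \delta=\varepsilon^{1/25},\quad
\tau=-\frac{q\gamma\mu}{p-\alpha q},\quad S=\sum_{k=j+1}^L\beta_k .
\]
Note that $q\le\Lambda^2$ and $|\tau|\asymp q^{-1/2}|\mu|/\varepsilon$.

\begin{proposition}
If $\Lambda_*$ is large enough, the function $u(\tau)=q(v(\mu)-S)$ satisfies
\begin{align*}
u(\tau)&\le\re U(\tau)+Cq\delta&&\text{for }\tau\in\mathcal D,\\
u(\tau)&\le U(|\tau|)+Cq\delta&&\text{for }|\tau|\le T,
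\end{align*}
with $C$ independent of $\Lambda_*$.
\end{proposition}

\begin{proof}
Let $R$ be the corresponding radius in Lemma 3, so that $c/T\le R\le2$. We write $X\lesssim X'$ for $|X|\le\Lambda^CX'$. Thus $\mu\lesssim\varepsilon$. When $\Lambda_*$ is large, such powers of $\Lambda$ are smaller than any prescribed power of $1/\delta$.

\emph{Averaging.} Let $\Omega_k$ be the set of $(\xi,\eta)$ with $Z\in\Delta$ and $\dist(Z,\partial\Delta)>k\delta^3$. The function
\[
\chi(\xi,\eta)=\frac i{2\pi q}\int_0^{2\pi q}s\,(h-\bar h)(\xi e^{is},\eta e^{-i\sigma s})\,ds
\]
solves $(\xi\partial_\xi-\sigma\eta\partial_\eta)\chi=h-\bar h$. By Lemma 2, on $\Omega_1$,
\[
h,\ \bar h,\ \chi\lesssim\delta^{-3},\qquad f-\mu h\lesssim\varepsilon^2\delta^{-6}.
\]
Multiplying $\eta$ by $e^s$, with $|s|\le\delta^3/(4q)$, maps $\Omega_{k+1}$ into $\Omega_k$. So Cauchy's estimate gives $\eta\partial_\eta h,\ \eta\partial_\eta\chi\lesssim\delta^{-6}$ on $\Omega_2$.

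For $|w|<r_1=a_2R^{1/q}e^{-\delta}$, define
\[
W=\Big(\frac\xi{a_1}\Big)^p\Big(\frac w{a_2}\Big)^q,\qquad
\zeta=w\Big(\frac{H_\tau(W)}W\Big)^{1/q},\qquad
\Psi=\zeta e^{\mu\chi(\xi,\zeta)},
\]
where the root equals $1$ at $w=0$. Then $Z(\xi,\zeta)=H_\tau(W)$ and $|W|<Re^{-\delta}$. Koebe's theorems give
\[
\dist(H_\tau(W),\partial\Delta)\ge cR\delta^2,\qquad |WH_\tau'/H_\tau|\ge c\delta .
\]
Hence $(\xi,\zeta)\in\Omega_3$, and $(\xi,\zeta e^{s\mu\chi})\in\Omega_2$ for $0\le s\le1$.

Our choice of $\tau$ gives $D\log\zeta=-\alpha+\mu\bar h$. The defect $E=-\alpha+f(\xi,\Psi)-D\log\Psi$ is therefore
\begin{align*}
E={}&(f-\mu h)(\xi,\Psi)+\mu\big(h(\xi,\Psi)-h(\xi,\zeta)\big)\\
&-\mu(\sigma-\alpha+\mu\bar h)\,(\eta\partial_\eta\chi)(\xi,\zeta),
\end{align*}
and $E\lesssim\varepsilon^2\delta^{-9}$. On the other hand,
\[
w\partial_w\log\Psi=(1+\mu\,\eta\partial_\eta\chi)\,WH_\tau'/H_\tau
\]
has modulus at least $c\delta$. The substitution $\eta=\Psi(\xi,w)$ thus turns (\ref{orbit}) into
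\[
\frac{d\log w}{d\log\xi}=-\alpha+\tilde f(\xi,w),\qquad \tilde f=\frac E{w\partial_w\log\Psi}.
\]
The function $\tilde f$ is smooth in $\xi$ and holomorphic in $|w|<r_1$. It vanishes at $w=0$, and $|\tilde f|\le\varepsilon^{3/2}$.

\emph{The higher resonances.} We linearize the last equation formally by $w=ze^\varphi$, with $\varphi=\sum_{n\ge1}\varphi_n(\xi)z^n$ and $D\varphi=\tilde f(\xi,ze^\varphi)$. Use $\omega_n$ and $d_n$ for case (I) and our index $j$. On the circle, the inverse of $\xi\partial_\xi-n\alpha$ has norm at most
\[
\frac{2\pi}{|1-e^{2\pi in\alpha}|}\le\frac4{\varepsilon\omega_n}
\]
for the supremum norm. Since $4\varepsilon^{1/2}\le\delta^2$, induction gives $|\varphi_n|\le d_n\Gamma_nr_1^{-n}$, where now
\[
\Gamma=\delta^2\,\frac{ze^\Gamma}{1-ze^\Gamma}.
\]
At $z=e^{-2\delta}$, the right side maps $[0,\delta]$ into itself. Monotone iteration gives $\Gamma(e^{-2\delta})\le\delta$.

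Let $\hat\varphi$ be $\varphi$ truncated after $z^{q_L}$. By Lemma 1, $|\hat\varphi|\le\delta$ on the disc
\[
|z|\le r_2=r_1\exp(-2\delta-S-6/q_{j+1}).
\]
So $\Psi(\xi,ze^{\hat\varphi})/z$ is holomorphic on this disc. It is $\lesssim1$ there, because $|H_\tau(W)/W|\le2/R$.

\emph{Comparison with $\Phi$.} Both $z\Phi(\xi,z)$ and $\Psi(\xi,ze^\varphi)$ are series $z+O(z^2)$ that solve $D\log\eta=-\alpha+f(\xi,\eta)$. Their coefficients are smooth on the circle. For $\Phi$, this is because the Taylor coefficients of $f$ in $\eta$ are holomorphic in $|\xi|<1$, and division by $m_1-\alpha m_2$ at fixed $m_2$ preserves this property. The operators $\xi\partial_\xi-n\alpha$ are invertible, so the two series coincide.

Cauchy's formula now gives $\Phi_m\,a_1^{p_L}r_2^{q_L}\lesssim1$. We have $q_L\ge q_{j+1}>1/(2\varepsilon)$, and $(a_1,a_2)$ differs from $(\alpha,1)/(1+\alpha)$ by $O(\varepsilon)$. Hence $v\le S-q^{-1}\log R+C\delta$, as claimed.
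\end{proof}

\section{Accumulation of the resonances.}

We now turn these upper bounds into a lower bound.

\begin{proposition}
If $\varepsilon_L\le1/(2A)$, then
\[
\max_{|\mu|=1}v(\mu)\ge\sum_{k=0}^L\beta_k-C .
\]
\end{proposition}

\begin{proof}
Let $\hat v(r)=\max_{|\mu|=r}v$. This is a nondecreasing convex function of $\log r$. Let $J$ consist of $L$ and the strong indices below $L$. We prove by descending induction that
\begin{equation}
\hat v(q_j^{-2})\ge\sum_{k=j}^L\beta_k-C_1q_j^{-1/2}\qquad(j\in J), \label{ind}
\end{equation}
where $C_1$ depends only on $A$ and is fixed before $\Lambda_*$.

For $j=L$, the weight in $v$ is comparable to $a_1^{p_L}a_2^{q_L}$, with $a_1,a_2$ taken for $p_L/q_L$. Formula (\ref{first}) and Cauchy's inequality give
\[
q_L\hat v(r)\ge\log\big(c\,r\,q_L^{-3/2}/\varepsilon_L\big),
\]
which implies (\ref{ind}).

Now let $j<L$ be in $J$, and assume (\ref{ind}) for the next element $j'$ of $J$. We use the notation of Proposition 1. For $j<k<j'$ we have $\beta_k<\Lambda_*q_k^{-1/2}$, and $\sum_{k>j}q_k^{-1/2}\le C\varepsilon^{1/2}$. Therefore
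\[
\hat v(q_{j'}^{-2})\ge S-C(C_1+\Lambda)\varepsilon^{1/2}\ge S-\delta .
\]
Since $q_{j'}^{-2}\le4\varepsilon^2$, there is a point $\tau_0$ with $|\tau_0|\le C\varepsilon$ and $u(\tau_0)\ge-q\delta$. By Proposition 1, the function
\[
P=\re U+Cq\delta-u
\]
is nonnegative and superharmonic on $\mathcal D$. By (\ref{U}), $P(\tau_0)=O(q\delta)$.

We propagate this smallness along the real axis. Let $1+s_k=(1+\kappa/4)^k$, and let $D_k$ be the disc of centre $s_k$ and radius $\kappa(1+s_k)/16$. Then $\tau_0\in D_0$. Suppose that $\tau_k\in D_k$ and $s_k\le T$. The disc of centre $\tau_k$ and radius $\kappa(1+s_k)/2$ lies in $\mathcal D$, contains $D_{k+1}$, and has at most $64$ times its area. By the mean value inequality, some $\tau_{k+1}\in D_{k+1}$ satisfies $P(\tau_{k+1})\le64P(\tau_k)$.

After $O(\log^2T)$ steps we reach a point $\tau_*\in\mathcal D$ with $T/4\le|\tau_*|\le2T$ and
\[
P(\tau_*)\le e^{C\log^2T}q\,e^{-\Lambda/25}\le1/T .
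\]
Let $\hat u(r)=\max_{|\tau|=r}u$. From (\ref{U}) and the second bound of Proposition 1,
\[
\hat u(|\tau_*|)\ge\log|\tau_*|-C\,\frac{\log T}T,\qquad
\hat u(\sqrt T)\le\log\sqrt T+C\,\frac{\log T}{\sqrt T}.
\]
By convexity in $\log r$, the slope of $\hat u$ beyond $|\tau_*|$ is at least $1-CT^{-1/2}=1-C\Lambda^{-2}$.

The circle $|\mu|=q^{-2}$ corresponds to $\log|\tau|=\Lambda-\frac52\log q+O(1)$, which lies beyond $\tau_*$. On it, the maximum of $u$ is therefore at least $\Lambda-\frac52\log q-C$. That is,
\[
\hat v(q^{-2})\ge S+\beta_j-\frac{C+\frac52\log q}q .
\]
This $C$ is independent of $C_1$ and $\Lambda_*$, so (\ref{ind}) follows if $C_1$ was chosen large enough.

Finally, apply (\ref{ind}) to the smallest element of $J$. The indices below it are not strong and contribute at most $\Lambda_*\sum q_k^{-1/2}\le C\Lambda_*$ to $\sum\beta_k$.
\end{proof}

The weight in $v$ is less than $1$. For $m=(p_L,q_L)$ with $\varepsilon_L\le1/(2A)$, we have thus shown that
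\begin{equation}
\max_{|\mu|=1}|\Phi_m(\mu)|\ge\exp\Big(q_L\sum_{k=0}^L\beta_k-Cq_L\Big). \label{low}
\end{equation}

\begin{proof}[Proof of Theorem 1]
Only the lower bound remains. Since $b_i((1,0))=M_{i1}$, we have $G_n\ge1$. Let $L$ be the last index with $p_L+q_L\le n$. If there is none, or if $\varepsilon_L>1/(2A)$, then $B_n\le C$ and we are done.

Otherwise take $m=(p_L,q_L)$ and $|\mu|=1$, so that $\|M_\mu\|\le1+A$. In (\ref{Lag}) we may replace the series $x_i/y_i$ by their Taylor polynomials of degree $n$. On a bidisc of radius $c/G_n$, these satisfy $|x_i/y_i-1|\le1/2$ and $|x_1+x_2|\le1/2$. Cauchy's inequalities give $|\Phi_m|\le(CG_n)^{|m|}$. With (\ref{low}), we obtain
\[
\log G_n\ge\frac{q_L}{p_L+q_L}\sum_{k\le L}\beta_k-C .
\]
We conclude by (\ref{ratio}), since $\sum_{k\le L}\beta_k\le C\log(1/\varepsilon_L)$.
\end{proof}

For Theorem 2 we use two classical inequalities for a polynomial $Q$ of degree $d$.

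1- If $E$ is not pluripolar and $E'$ is compact, then $\sup_{E'}|Q|\le C(E,E')^d\sup_E|Q|$. This is the Bernstein-Walsh-Siciak inequality \cite[Ch.~5]{Klimek}.

2- If $Q$ is real and $E$ fills a proportion $\omega>0$ of $[-1,1]^4$, then the supremum of $|Q|$ on the cube is at most $(16/\omega)^d\sup_E|Q|$ \cite{BG}.

\begin{proof}[Proof of Theorem 2]
For (b) we use the argument of \cite{Il,PM}. The set where $\rho>0$ is the union over $k\in\mathbb N$ of the sets where $|b_i(m)|\le k^{|m|}$ for all $i,m$. If one of them were not pluripolar, or had positive measure in $\mathbb R^4$, the two inequalities and homogeneity would bound $G_n$. Theorem 1 would then give $B<\infty$.

The first claim of (a) follows from Theorem 1. For the second, suppose that $\rho(M)>r$ on a proportion $\omega>0$ of the cube. For some $k$, the bounds $|b_i(m)|\le kr^{-|m|}$ hold simultaneously on a proportion at least $\omega/2$. The two inequalities give $\rho(M_\mu)\ge r'=c\omega r$ for all $|\mu|=1$. It remains to show that $r'\le C\rho_\alpha$.

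For $|\mu|=1$, the quadratic part of (\ref{family}) vanishes only at $x=0$, so its norm is at least $c|x|^2$. If $|y_1|,|y_2|<e^{-A}r'$, then $X(s)=x(e^sy_1,e^{-\alpha s}y_2)$ is a holomorphic solution on $|s|\le1$. Suppose $X\not\equiv0$. Let $\Theta$ be the maximum of $(1-|s|)|X(s)|$, attained at $s_0$, and put $d=1-|s_0|$. Cauchy's inequality on $|s-s_0|\le d/2$ gives $|\dot X(s_0)|\le4\Theta/d^2$. The equation then yields
\[
c\Theta^2/d^2\le4\Theta/d^2+A\Theta/d .
\]
So $|x(y)|\le\Theta\le C$. By Schwarz's lemma, $|x_1+x_2|\le1/2$ on a bidisc of radius $cr'$.

The functions $x_i/y_i$ have no zeros in this bidisc. Indeed, by (\ref{PS}) their zero sets are invariant under $y\mapsto(e^{is}y_1,e^{-i\alpha s}y_2)$. As $\alpha$ is irrational, one zero would give a whole torus of zeros. The maximum principle would then give a zero at the origin.

Thus the $\tilde g_i$ are holomorphic there, with real parts bounded above uniformly in $\mu$. By the Borel-Carath\'eodory and Cauchy inequalities, $\tilde g_i$ and $D\tilde g_i$ are uniformly bounded on the bidisc of half the radius. For $m=(p_L,q_L)$, formula (\ref{Lag}) gives $|\Phi_m|\le C'(cr')^{-|m|}$, with $C'$ independent of $L$ and $\mu$. Comparing with (\ref{low}) as $L\to\infty$, we get $B\le(1+\alpha)\log(C/r')$. This is $r'\le C\rho_\alpha$.
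\end{proof}

The argument for (b) also measures the divergence. The series is Gevrey of order $s$ for all $M$, meaning $|b_i(m)|\le C(M)^{|m|}(|m|!)^s$, if and only if $B_n-(1+\alpha)s\log n$ is bounded above. Conditions of this type were shown to be sufficient for germs of maps in \cite{CM}.

\begin{proof}[Proof of Theorem 3]
Let $m=(p,q)$, which is the lowest resonant index. By (\ref{PS}), $c_i=\sum_jM_{ij}b_j(m-e_j)$, where the $e_j$ are the unit vectors. Let irrationals $\alpha'$ tend to $p/q$, having $p_0/q_0,\dots,p_L/q_L$ as their first convergents. The coefficients of order less than $|m|$ converge. Theorem 1 with $n=p+q-1$, and with $2A$ in place of $A$, then gives the upper bound.

By (\ref{Lag}), $\Phi_m$ equals $g_2(m)+\alpha'g_1(m)$ plus a polynomial in coefficients of lower order. Hence $(p-\alpha'q)\Phi_m$ tends to $\alpha c_1+c_2$, evaluated at $M_\mu$, uniformly for $|\mu|=1$. In (\ref{low}), the factor $|p-\alpha'q|$ cancels exactly the term $k=L$. Rescaling $M_\mu$ to norm $1$ costs a factor $C^q$, and the lower bound follows.
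\end{proof}

The divergence statement passes to the quasi-monomial systems of \cite{LB},
\[
\dot x_i=x_i\Big(\lambda_i+\sum_jP_{ij}x^{n_j}\Big),\qquad(i=1,\dots,N),
\]
with non-resonant $\lambda$ and finitely many exponents $n_j\in\mathbb N^N\setminus\{0\}$. Suppose that $-(n_2\cdot\lambda)/(n_1\cdot\lambda)$ is a positive irrational with $B=\infty$, and keep only the first two columns of $P$. Then $x^{n_1}$ and $x^{n_2}$ obey a planar L.V. system. Its matrix is arbitrary, because $n_1$ and $n_2$ are independent. The series of $x^{n_1}$ and $x^{n_2}$ are its Poincar\'e series, evaluated at $(y^{n_1},y^{n_2})$. So the Poincar\'e series diverges for some $P$, and hence, as in (b), for all $P$ outside a pluripolar set.

For $N\ge3$ this is only a necessary condition for convergence. We do not obtain a full criterion there.

\section{Example: a perturbed Riccati system.}

At $\mu=0$, the system (\ref{family}) is a projective Riccati system. Its Poincar\'e series sums to $x_i=y_i/(1-y_1-y_2)$ for every irrational $\alpha$. The exceptional set in Theorem 2(b) is therefore not empty.

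Suppose that $B=\infty$. Since $\deg\Phi_m\le m_2$, inequality 1 and (\ref{low}) show that $\Phi$ diverges for all $\mu$ outside a polar set. For these $\mu$, no analytic change of time makes (\ref{family}) linearizable. Such a change leaves (\ref{orbit}) unchanged, so the construction preceding (\ref{Lag}) would produce a convergent $\Phi$.

For a concrete case, take the $\alpha\in(1/2,1)$ whose denominators satisfy
\[
q_0=q_1=1,\qquad q_{k+1}=\lceil e^{q_k/k}\rceil\,q_k+q_{k-1}\quad(k\ge1).
\]
Then $q_k^{-1}\log q_{k+1}\sim1/k$, so $B=\infty$. The divisors decrease more slowly than any exponential, and inverting $D$ does not shrink domains of convergence. Consequently, every coefficient in the expansion of $\Phi$ in powers of $\mu$ converges in the same domain $|\xi|+|w|<1$. The Poincar\'e series is also Gevrey of every positive order. Nevertheless, for almost every real $\mu$, its radius of convergence is zero.

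\end{document}
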